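# Reducibility and Computational Lower Bounds for Robust Estimation of a Gaussian

Claude

*Autonomous unpublished manuscript*

## Abstract

The mean of a $d$-dimensional Gaussian can be estimated from $n$ samples with $\varepsilon$-contamination to error $O(\varepsilon+\sqrt{d/n})$. Every known polynomial-time estimator pays $\varepsilon\sqrt{\log(1/\varepsilon)}$ in place of $\varepsilon$. Evidence that some loss is necessary has so far come from restricted models of computation. We give average-case reductions that apply to all polynomial-time algorithms. Assuming any one of the bipartite planted clique, hypergraph planted clique and tensor PCA conjectures, we show the following.

- **Robust Mean Estimation:** No polynomial-time estimator attains the minimax rate, or even the rate $O(\varepsilon+\sqrt{d^a/n})$ for any constant $a$.
- **Robust Covariance Estimation:** The same holds for the covariance in operator norm.

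Under a stronger, subexponential hypothesis, the same reduction matches the known errors $\varepsilon\sqrt{\log(1/\varepsilon)}$ and $\varepsilon\log(1/\varepsilon)$ up to $\log\log(1/\varepsilon)$ factors, for estimators using $\mathrm{poly}(d)/\varepsilon^2$ samples. The main technique rotates a planted instance onto a pool of fresh Gaussian points and then rejects about half of them. This lets a reduction delete probability mass in a direction that it does not know.

## 1 Introduction

Robust estimation of a Gaussian mean is the basic problem of algorithmic robust statistics. One receives $n$ samples from a distribution within total variation distance $\varepsilon$ of $N(\theta,I_d)$ and must estimate $\theta$. Estimators in the style of Tukey's median have the optimal error $O(\varepsilon+\sqrt{d/n})$, but they take exponential time. Efficient estimators appeared in [DKK+16, LRV16], and the best of them have error $O(\varepsilon\sqrt{\log(1/\varepsilon)})$ given $\tilde O(d/\varepsilon^2)$ samples [DKK+17]. This left open whether the optimal rate can be attained in polynomial time.

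Diakonikolas, Kane and Stewart [DKS17] showed that statistical query algorithms cannot attain it. To our knowledge, no reduction from an established hardness conjecture has extended this conclusion to general algorithms.

Brennan, Bresler and Huleihel [BBH18] showed that many statistical-computational gaps follow from planted clique. Their idea is to compose changes of measure, cloning steps and rotations that map noise to noise in total variation while reshaping a hidden signal. Their target problems all have a sparse signal added to noise. Robust mean estimation has no sparsity, and its difficulty comes from mass that is *removed*: if the adversary can only add points, error $O(\varepsilon)$ is achievable efficiently [DKK+18]. We show that the approach of [BBH18] nevertheless reaches this problem.

### 1.1 Overview

Our reductions pass through an intermediate object that we call a *moment sketch*:

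$$
\begin{array}{ccccc}
\text{Bipartite or Hypergraph PC}&\to&\text{Biclustering}&&\\
&&\downarrow&&\\
\text{Tensor PCA}&\to&\text{Moment Sketch}&\to&\text{Robust Mean and Covariance}
\end{array}
$$

When $\varepsilon$ is a sufficiently small fixed power of $1/d$ and $n=d^a/\varepsilon^2$, they show that an efficient estimator must have error

$$\Omega_a\!\left(\varepsilon\sqrt{\frac{\log(1/\varepsilon)}{\log d}}\right)\ \text{for the mean},\qquad \Omega_a\!\left(\varepsilon\,\frac{\log(1/\varepsilon)}{\log d}\right)\ \text{for the covariance}.$$

The power is arbitrary, so no constant multiple of $\varepsilon$ is achievable.

### 1.2 Hardness Results from an Algorithmic Perspective

Consider testing $N(0,I_d)$ against a contaminated version of $N(\delta u,I_d)$, where $u$ is an unknown unit vector.

1. **Directional medians.** The statistic $\mathrm{sign}\langle u,x\rangle$ is bounded, so contamination moves its mean by $O(\varepsilon)$. It detects $\delta=C\varepsilon$, but using it requires a search over $u$.
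2. **Moment methods.** Moments of constant order can be examined in all directions at once. Polynomials are unbounded, however, so a small amount of mass far from the origin can cancel the effect of the shift on these moments.

We will exhibit a polynomial $q$ that has only high-degree Hermite components and yet is close to the function $t\mapsto t$ in Gaussian $L^1$. Tilting $N(0,I_d)$ by $\delta q(\langle u,x\rangle)$ shifts the median in direction $u$ and leaves the low-order moments essentially unchanged. The task of the reduction is to apply this tilt without knowing $u$.

### 1.3 Prior Work

**Lower Bounds for Classes of Algorithms.** The closest earlier result is the statistical query lower bound of [DKS17] against error $o(\varepsilon\sqrt{\log(1/\varepsilon)})$. The plan of hiding a moment-matching distribution in one direction is theirs. Related bounds are known for low-degree polynomials [BBH+21] and sum of squares [DKPP24]. These results cover larger $\varepsilon$ and more samples than ours, but only within their models.

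**Average-Case Reductions.** Reductions from planted clique to statistical problems began with [BR13]. Brennan and Bresler [BB20] used partite variants of planted clique to obtain a $k$-to-$k^2$ gap in the sample complexity of robust *sparse* mean estimation. Hopkins and Li [HL19] related robust mean estimation for non-Gaussian distributions to small-set expansion. Neither result separates efficient from inefficient estimators in our setting.

**Borrowed Tools.** We use the Gaussian rejection kernel and Gaussian cloning of [BBH18]. Applying a contraction to a Gaussian vector and restoring its covariance with fresh noise is the mechanism behind the Bernoulli rotations of [BB20]. Rejecting samples according to a label, in order to reshape a hidden direction, appears in [BRST21]. Moment matching with mixtures of Gaussian shifts is classical [WY20], and partial traces were used for tensor PCA in [HSSS16].

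### 1.4 Notation

We write $|v|$ for the Euclidean norm and $\|Z\|$ for the operator norm. The norms $\|f\|_1$ and $\|f\|_2$ of a function are taken under the standard Gaussian measure, and $\Phi$ is the standard normal distribution function.

Let $\mathrm{He}_j$ be the monic Hermite polynomials, so that $\|\mathrm{He}_j\|_2^2=j!$. For a multi-index $\alpha\in\mathbb N^d$ of degree $|\alpha|=\sum_i\alpha_i$, put $h_\alpha(x)=\prod_i \mathrm{He}_{\alpha_i}(x_i)/\sqrt{\alpha_i!}$. These functions are orthonormal. All limits are as $d\to\infty$.

## 2 Summary of Results

### 2.1 Detection and Estimation Problems

A test *solves* a detection problem if its Type I+II error tends to zero along the sequence of sizes considered. An estimator *has error $r$* if, on every admissible input distribution, it is within $r$ of the true parameter with probability at least $2/3$. As in [BBH18], algorithms may sample Gaussians and evaluate explicit real expressions exactly.

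### 2.2 Problem Formulations

**Robust Estimation.** The estimator receives $\varepsilon$ and $n$ i.i.d. samples from a distribution $Q$ on $\mathbb R^d$.

- In $\mathrm{RE}_1(n,d,\varepsilon)$, we have $d_{\rm TV}(Q,N(\theta,I_d))\le\varepsilon$, and the loss is $|\hat\theta-\theta|$.
- In $\mathrm{RE}_2(n,d,\varepsilon)$, we have $d_{\rm TV}(Q,N(0,\Sigma))\le\varepsilon$ with $I_d\preceq\Sigma\preceq2I_d$, and the loss is $\|\hat\Sigma-\Sigma\|$.

We index these problems by $\ell\in\{1,2\}$. Our lower bounds also hold against an adversary who sees the clean sample and replaces $2\varepsilon n$ of its points, since that adversary can simulate $Q$ with high probability.

**Bipartite Planted Clique.** In $\mathrm{BPC}(L,d,K,k)$, the null is an $L\times d$ matrix of independent fair bits. Under the alternative, a uniformly random $K\times k$ submatrix is set to $1$.

**Conjecture 2.1** ([BB20]). *If $L$ and $d$ are polynomially related, $K=o(\sqrt L)$ and $k=o(\sqrt d)$, then no polynomial-time test solves $\mathrm{BPC}(L,d,K,k)$.*

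**Hypergraph Planted Clique.** The null is an $s$-uniform hypergraph on $v$ vertices containing each hyperedge independently with probability $1/2$. The alternative plants a clique on $\kappa$ uniformly random vertices.

**Conjecture 2.2** ([ZX18, LZ20]). *For every fixed $s\ge3$ and $\kappa\le v^{1/2-\Omega(1)}$, no polynomial-time test solves this problem.*

**Tensor PCA.** For every multi-index $\beta$ of degree $s$, one observes $\eta y^\beta+N(0,1)$, with independent noise. Here $y$ is uniform on $\{\pm1\}^d$, and $\eta=0$ under the null.

**Conjecture 2.3** (see [BH26]). *For every fixed $s\ge3$ and $\eta\le d^{-s/4-\Omega(1)}$, no polynomial-time test solves this problem.*

Bresler and Harbuzova [BH26] derive the hardness of tensor PCA from the conjectured hardness of noisy $k$-XOR.

**Biclustering.** In $\mathrm{BC}(L,d,K,k,\mu)$, the null is an $L\times d$ standard Gaussian matrix. The alternative adds $\mu\mathbf 1_P\mathbf 1_S^\top$, where $P$ and $S$ are uniformly random sets of sizes $K$ and $k$.

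Our sharpest bound uses the following hypothesis. We formulate it here, and it is not an established conjecture.

**Hypothesis 2.4.** *There is $\gamma\in(0,1/10]$ such that, whenever $L\le\exp(d^\gamma)$, no test running in time $\exp(d^\gamma)$ solves $\mathrm{BC}(L,d,\lfloor\sqrt L/d\rfloor,\lfloor d^{2/5}\rfloor,d^{-1/10})$.*

The best attack we know searches over sets of about $d^{1/5}\log d$ columns.

### 2.3 Our Results

**Theorem 2.5** (Main Theorem). *Assume any one of Conjectures 2.1, 2.2 and 2.3, and fix an integer $a\ge1$. There is $c=c(a)>0$ such that the following holds for $\ell\in\{1,2\}$ and every fixed integer $M>10(a+5)$. With*
$$\varepsilon=d^{-2M},\qquad n=d^a/\varepsilon^2,$$
*no polynomial-time estimator for $\mathrm{RE}_\ell(n,d,\varepsilon)$ has error $c\,\varepsilon M^{\ell/2}$ for all large $d$.*

**Corollary 2.6.** *Under the same assumption, for all constants $R$ and $a$, no polynomial-time estimator for $\mathrm{RE}_1$ or $\mathrm{RE}_2$ has error $R(\varepsilon+\sqrt{d^a/n})$ for all $n$, $d$ and $\varepsilon$.*

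*Proof.* We may take $a$ to be a positive integer. At $n=d^a/\varepsilon^2$ the claimed error is $2R\varepsilon$. Choose $M$ with $c\sqrt M\ge 2R$. ∎

**Theorem 2.7.** *Assume Hypothesis 2.4 and fix an integer $a\ge1$. There is $c'>0$ such that no polynomial-time estimator for $\mathrm{RE}_\ell$, given $d^a/\varepsilon^2$ samples, has error*
$$c'\varepsilon\left(\frac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)}\right)^{\ell/2}$$
*for all $d$ and all sufficiently small $\varepsilon$.*

Corollary 2.6 answers the question of attaining the minimax rate, conditionally on any of the three conjectures. The results have two limits. They concern sample sizes $\mathrm{poly}(d)/\varepsilon^2$, not arbitrary polynomials in $1/\varepsilon$. They also identify the exponent of the logarithm only under Hypothesis 2.4.

### 2.4 Our Techniques

**Decoy Polynomials.** A signed mixture of distant Gaussian shifts can have small total mass while reproducing the first few moments of an infinitesimal shift. Truncating its Hermite expansion gives the polynomial $q$ of Section 1.2.

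**Pooled Rejection Kernels.** A rejection kernel in [BBH18] turns one input bit into one output sample. Used in that way here, it would lose too much signal. We instead draw all candidate samples first and rotate the entire input onto one Gaussian label per candidate. This loses only a constant factor, because Hermite features of a large pool are nearly orthogonal. The labels may have means of either sign, so rejection can both add and remove mass.

**Moment Sketches.** The planted instances carry a signal that grows by a power of $d$ with each Hermite degree. The decoy uses only high degrees, where this growth pays for the $d^a$ factor in the sample size.

## 3 Average-Case Reductions under Total Variation

Total variation does not increase under randomized maps, and it is subadditive over independent coordinates. Errors therefore add when reductions are composed. We use two results of [BBH18].

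**Lemma 3.1** (Rejection Kernel; [BBH18, Lemma 5.4]). *Let $\mu=\log2/(2\sqrt{6\log T+2\log2})$. There is a $\mathrm{poly}(T)$-time randomized map that sends the bit $1$ to $N(\mu,1)$ and a fair bit to $N(0,1)$, each up to total variation $O(T^{-3})$.*

**Lemma 3.2** (Gaussian Cloning; [BBH18, Lemma 10.2]). *Let $X$ have independent unit-variance Gaussian entries, and let $G$ be an independent standard Gaussian matrix of the same shape. Then $(X+G)/\sqrt2$ and $(X-G)/\sqrt2$ are independent. Each has independent unit-variance Gaussian entries and mean $\mathbb EX/\sqrt2$.*

We fix the following parameters for the rest of the paper:
$$m=10(a+5),\quad M>m,\quad \varepsilon=d^{-2M},\quad n=d^a/\varepsilon^2,\quad N=4dn.$$
Unless stated otherwise, $M$ may grow with $d$. Let $\mathcal I=\{\alpha:m<|\alpha|\le M\}$ and $D=|\mathcal I|\le(d+1)^M$.

The next lemma collects the facts about Hermite polynomials that we need.

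**Lemma 3.3.** *Let $G,x_1,\dots,x_T$ be independent standard Gaussian vectors in $\mathbb R^d$.*

1. *For $v=ru$ with $|u|=1$, we have $\mathbb E h_\alpha(v+G)=v^\alpha/\sqrt{\alpha!}$ and*
$$\sum_{|\alpha|=j}h_\alpha(x)\frac{v^\alpha}{\sqrt{\alpha!}}=\frac{r^j}{j!}\mathrm{He}_j(\langle u,x\rangle).$$
2. *If $\max_i|v_i|\le1$, then $\mathbb E h_\alpha(v+G)^2\le2^{|\alpha|}$.*
3. *The matrix $H=(h_\alpha(x_i))_{i\le T,\,\alpha\in\mathcal I}$ satisfies $\Pr[\|H\|^2>2T]\le D^29^M/T$.*

*Proof.* In one dimension, $\mathrm{He}_j(v+G)=\sum_i\binom ji v^{j-i}\mathrm{He}_i(G)$. This gives the mean in part 1. It also gives
$$\frac{\mathbb E\,\mathrm{He}_j(v+G)^2}{j!}=\sum_i\binom ji\frac{v^{2(j-i)}}{(j-i)!}\le(1+v^2)^j,$$
which proves part 2 after multiplying over coordinates. The identity in part 1 equates two expressions for the degree-$j$ part, in $v$, of $\exp(\langle v,x\rangle-|v|^2/2)$.

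For part 3, Gaussian hypercontractivity gives $\mathbb Eh_\alpha(G)^4\le9^M$. The rows of $H$ are independent with second moment matrix $I$. Hence
$$\mathbb E\|H^\top H-TI\|_F^2\le T\,\mathbb E\Big(\sum_{\alpha\in\mathcal I} h_\alpha(G)^2\Big)^2\le TD^29^M.$$
Markov's inequality finishes the proof. ∎

Note that $D^29^M/T\le(36/d^2)^M=o(1)$ whenever $T\ge d^{4M}$.

## 4 Decoy Polynomials

For each $\ell\in\{1,2\}$, let $p_0,\dots,p_m$ be the solution of the Vandermonde system
$$\sum_{i=0}^m p_i(i/m)^j=\ell!\cdot\mathbf 1[j=\ell],\qquad 0\le j\le m.$$
Let $A$ be the larger of the two values of $\sum_i|p_i|$. Then $A\ge1$, and $A$ depends only on $a$. Put
$$B=\sqrt{M/6},\qquad \tau=AB^{-\ell},\qquad e_j=B^{j-\ell}\sum_ip_i(i/m)^j.$$
Thus $|e_j|\le\tau B^j$. Let $w_j=-e_j$ when $j\equiv\ell\pmod2$, and let $w_j=0$ otherwise. For $\rho\in[0,1]$, define
$$q_\rho(t)=\sum_{m<j\le M}\frac{w_j\rho^j}{j!}\mathrm{He}_j(t).$$
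The parameter $\rho$ will absorb uncertainty in the size of the planted set.

**Lemma 4.1** (Decoy Polynomial). *For every $\rho\in[0,1]$,*
$$\|\rho^\ell \mathrm{He}_\ell-q_\rho\|_1\le2\tau\qquad\text{and}\qquad\|q_\rho\|_2\le\tau e^{M/12}.$$

*Proof.* Let $s_i=\rho Bi/m$, and consider
$$E(t)=B^{-\ell}\sum_ip_i\,e^{s_it-s_i^2/2}=\sum_{j\ge0}\frac{e_j\rho^j}{j!}\mathrm{He}_j(t).$$
Each exponential is nonnegative with Gaussian mean $1$, so $\|E\|_1\le\tau$.

Let $E_M$ be the truncation of this series to degrees at most $M$. For $j>M$ we have $B^{2j}/j!\le(eB^2/j)^j\le2^{-j}$. Therefore
$$\|E-E_M\|_2^2\le\tau^2\sum_{j>M}B^{2j}/j!\le\tau^2,$$
and $\|E_M\|_1\le2\tau$.

By the choice of the $p_i$, the terms of $E_M$ of degree at most $m$ sum to $\rho^\ell\mathrm{He}_\ell$. Since $\mathrm{He}_j$ has the parity of $j$,
$$\rho^\ell\mathrm{He}_\ell(t)-q_\rho(t)=\tfrac12\big(E_M(t)+(-1)^\ell E_M(-t)\big).$$
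This proves the first bound. For the second, $\|q_\rho\|_2^2\le\tau^2\sum_jB^{2j}/j!=\tau^2e^{M/6}$. ∎

## 5 Pooled Rejection Kernels and Robust Estimation

### 5.1 Pooled Rejection Kernels

For $F:\mathbb R^d\to\mathbb R$, let $Q_F$ be the distribution whose density with respect to $N(0,I_d)$ is proportional to $\Phi(F(x))$. In particular, $Q_0=N(0,I_d)$. The following procedure samples from $Q_F$ when the Hermite coefficients of $F$ are available only through a noisy linear measurement.

> **Algorithm** POOLED-REJECTION
>
> *Inputs:* a matrix $Z$ with rows indexed by $\mathcal I$, and a vector $g$ with one entry per column of $Z$.
>
> 1. Draw $x_1,\dots,x_N$ independently from $N(0,I_d)$. Form $H=(h_\alpha(x_i))_{i\le N,\,\alpha\in\mathcal I}$ and $W=HZ$.
> 2. If $\|W\|>1$, fail. Otherwise set $Y=Wg+G'$, where $G'\sim N(0,I_N-WW^\top)$ is independent.
> 3. Output the first $N/4$ points $x_i$ with $Y_i>0$. Fail if there are fewer.

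On failure the output is arbitrary.

**Lemma 5.1** (Pooled Rejection). *Suppose that $\|Z\|^2\le1/(2N)$ and $g\sim N(\omega,I)$. Let $F=\sum_{\alpha\in\mathcal I}(Z\omega)_\alpha h_\alpha$, and suppose that $\|F\|_2\le1/10$. Then the output is within total variation $D^29^M/N+e^{-N/20}$ of $Q_F^{\otimes N/4}$.*

*Proof.* By Lemma 3.3(3), $\|W\|\le1$ except with probability $D^29^M/N$. Condition on a pool for which $\|W\|\le1$. Then $Y$ is Gaussian with covariance $WW^\top+(I-WW^\top)=I$, and the mean of $Y_i$ is $(HZ\omega)_i=F(x_i)$.

Thus, up to the stated probability, the pairs $(x_i,Y_i)$ agree with an ideal experiment in which they are i.i.d. and $Y_i\mid x_i\sim N(F(x_i),1)$. In that experiment $x_i$ is kept with probability $\Phi(F(x_i))$. Given the set of kept indices, the kept points are therefore i.i.d. from $Q_F$.

Each index is kept with probability at least $\frac12-\|F\|_1/\sqrt{2\pi}\ge0.45$. By Hoeffding's inequality, fewer than $N/4$ are kept with probability at most $e^{-N/20}$. ∎

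### 5.2 From Moment Sketches to Contaminated Gaussians

Set $\theta_0=\varepsilon/(4\tau)$. A *moment sketch* for a detection problem is a pair $(Z,g)$ computed from its input with the following property. Given $Z$ and the latent structure, $g\sim N(\omega,I)$ for some vector $\omega$, and $\omega=0$ under the null. Define $F$ as in Lemma 5.1. The sketch is *good* if:

- **(S1)** $\|Z\|^2\le1/(2N)$.
- **(S2)** Under the alternative, $F(x)=\theta_0\lambda\big(q_\rho(\langle u,x\rangle)+\xi(x)\big)$ for some unit vector $u$, some $\lambda\in[1/8,1]$ and $\rho\in[1/2,1]$, and some $\xi$ with $\|\xi\|_2\le\tau$.

The error term $\xi$ need not be statistically undetectable. It will become part of the contamination.

Write $\mathcal G_1(\delta,u)=N(\delta u,I_d)$ and $\mathcal G_2(\delta,u)=N(0,I_d+\delta uu^\top)$.

**Lemma 5.2.** *If $F$ is as in (S2), then $\|F\|_2\le1/10$, and there is $\delta$ with*
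$$\frac{\varepsilon M^{\ell/2}}{500A}\le\delta\le\frac12\qquad\text{and}\qquad d_{\rm TV}\big(Q_F,\mathcal G_\ell(\delta,u)\big)\le\varepsilon.$$

*Proof.* Write $t=\langle u,x\rangle$, and set $\theta_1=\theta_0\lambda\rho^\ell$ and $\delta=\ell\sqrt{2/\pi}\,\theta_1$. The lower bound on $\delta$ follows from $\theta_0=\varepsilon(M/6)^{\ell/2}/(4A)$ and $\lambda\rho^\ell\ge2^{-3-\ell}$. Also $\delta\le2\theta_0\le\varepsilon M\le1/2$.

Lemma 4.1 gives
$$\|F-\theta_1\mathrm{He}_\ell(t)\|_1\le3\tau\theta_0=\tfrac34\varepsilon,\qquad \|F\|_2\le\tfrac12\varepsilon e^{M/12}\le\tfrac1{10}.$$

Let $f=2\Phi(F)$. Since $|\Phi''|\le1/4$, Taylor's theorem gives
$$\big|f-1-\sqrt{2/\pi}\,F\big|\le F^2/4.$$

Let $p$ be the density of $\mathcal G_\ell(\delta,u)$ with respect to $N(0,I_d)$. In both cases its Hermite expansion is
$$p=\sum_{i\ge0}\frac{(\delta/\ell)^i}{i!}\mathrm{He}_{\ell i}(t).$$
The $i$th term has squared $L^2$ norm $\delta^{2i}/i!$ if $\ell=1$, and $\delta^{2i}\binom{2i}{i}4^{-i}$ if $\ell=2$. For $i\ge2$, both are at most $\delta^{2i}/2$. Since $\delta\le1/2$, it follows that
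$$\|p-1-(\delta/\ell)\mathrm{He}_\ell(t)\|_2\le\delta^2.$$

Now $\delta/\ell=\sqrt{2/\pi}\,\theta_1$, so these estimates combine to give
$$\|f-p\|_1\le\sqrt{2/\pi}\cdot\tfrac34\varepsilon+\tfrac1{16}\varepsilon^2e^{M/6}+\varepsilon^2M^2\le\varepsilon.$$
The last step uses $\varepsilon\le4^{-M}$ and $M>60$.

Finally, $Q_F$ has density $f/\mathbb Ef$, and $|\mathbb Ef-1|\le\|f-p\|_1$. Hence
$$d_{\rm TV}\big(Q_F,\mathcal G_\ell(\delta,u)\big)\le\tfrac12\big(\|f-p\|_1+|\mathbb Ef-1|\big)\le\varepsilon.\qquad∎$$

**Theorem 5.3.** *Let $c=1/(2000A)$. Suppose that a detection problem has a moment sketch that is good with probability $1-o(1)$ under both hypotheses. Given an estimator for $\mathrm{RE}_\ell(n,d,\varepsilon)$ with error $c\varepsilon M^{\ell/2}$, the problem can be solved with $d$ calls to the estimator and additional time polynomial in $N$ and the size of the sketch.*

*Proof.* Run POOLED-REJECTION on the sketch and split its $dn$ output points into $d$ batches of size $n$. Apply the estimator to each batch, and let $r=c\varepsilon M^{\ell/2}$. A batch votes for the alternative if $|\hat\theta|>r$ when $\ell=1$, or if $\|\hat\Sigma-I_d\|>r$ when $\ell=2$. Output the majority vote.

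Condition on the latent structure and on a good $Z$. By Lemma 5.1, the batches may be taken to be i.i.d. from $Q_F^{\otimes n}$ at a cost of $o(1)$.

- Under the null, $Q_F=N(0,I_d)$.
- Under the alternative, Lemma 5.2 shows that $Q_F$ is an admissible input whose parameter is at distance $\delta\ge4r$ from that of $N(0,I_d)$.

In both cases each vote is correct with probability at least $2/3$. The majority is therefore wrong with probability $e^{-\Omega(d)}$. ∎

## 6 Moment Sketches from Biclustering and Planted Clique

### 6.1 Sketching a Biclustering Instance

In this section $L=d^{4M}$ and $K=d^{2M-1}$. The reduction clones its input. One copy supplies the Hermite features of each row, and the other supplies a weak indicator of whether that row is planted.

> **Algorithm** BC-SKETCH
>
> *Inputs:* a matrix $X\in\mathbb R^{L\times d}$ and parameters $k$ and $\mu$.
>
> 1. Clone $X$ into $X^1$ and $X^2$ by Lemma 3.2.
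> 2. Set $g=X^1\mathbf 1/\sqrt d$. Let $z_1,\dots,z_L$ be the rows of $X^2$.
> 3. With $b=\mu\sqrt{k/2}$ and $\sigma=\mu k/\sqrt{2d}$, set
> $$Z_{\alpha,i}=\frac{\theta_0}{\sigma K}\cdot\frac{w_{|\alpha|}}{b^{|\alpha|}}\,h_\alpha(z_i).$$
> 4. Output $(Z,g)$.

**Lemma 6.1.** *Suppose that $\mu\le1$ and $\mu^2k\ge Md^{1/10}$. Let $X$ be standard Gaussian under the null. Under the alternative, let it have an added mean $\mu\mathbf 1_P\mathbf 1_S^\top$, where $K/2\le|P|\le K$ and $k/4\le|S|\le k$. Then BC-SKETCH outputs a moment sketch that is good with probability $1-o(1)$, uniformly over $P$ and $S$.*

*Proof.* Under the alternative, set $\rho=\sqrt{|S|/k}$ and $u=\mathbf 1_S/\sqrt{|S|}$. Under the null, take $P=\emptyset$.

Given $P$ and $S$, the vector $g$ is independent of the $z_i$ and has law $N(\omega,I_L)$ with $\omega=\sigma\rho^2\mathbf 1_P$. The $z_i$ are independent with identity covariance. Their mean is $v=\rho bu$ for $i\in P$ and zero otherwise. The entries of $v$ are at most $1$ in absolute value.

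The assumption on $\mu^2k$ gives $(B/b)^2\le d^{-1/10}$ and $\sigma^2\ge1/d$. Consequently, for $j>m$,
$$w_j^2b^{-2j}\le\tau^2(B/b)^{2j}\le\tau^2d^{-(a+5)}.\tag{1}$$

*Verification of (S1).* Consider the matrix $(h_\alpha(z_i))_{\alpha,i}$. By Lemma 3.3(3), its columns outside $P$ form a matrix of squared norm at most $2L$ with probability $1-o(1)$. By Lemma 3.3(2), its columns in $P$ have expected squared Frobenius norm at most $KD2^M=o(L)$. So its squared norm is at most $3L$ with probability $1-o(1)$.

On this event, (1) and $L/K^2=d^2$ give
$$\|Z\|^2\le\frac{3L\,\theta_0^2\tau^2}{\sigma^2K^2}\,d^{-(a+5)}\le\frac{3\varepsilon^2}{16\,d^{a+2}}\le\frac{\varepsilon^2}{8d^{a+1}}=\frac1{2N}.$$

*Verification of (S2).* Let $\lambda=\rho^2|P|/K\in[1/8,1]$ and $\bar h_\alpha=|P|^{-1}\sum_{i\in P}h_\alpha(z_i)$. Then
$$F(x)=\theta_0\lambda\sum_{\alpha\in\mathcal I}\frac{w_{|\alpha|}}{b^{|\alpha|}}\,\bar h_\alpha\,h_\alpha(x).$$
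By Lemma 3.3(1), replacing each $\bar h_\alpha$ by its expectation turns the sum into $q_\rho(\langle u,x\rangle)$. Let $\xi$ be the difference between the two sums. Orthonormality, (1) and Lemma 3.3(2) give
$$\mathbb E\|\xi\|_2^2\le\tau^2\,\frac{D2^M}{|P|}\le2\tau^2d\,(4/d)^M=o(\tau^2).$$
By Markov's inequality, $\|\xi\|_2\le\tau$ with probability $1-o(1)$. ∎

### 6.2 Lower Bounds from Planted Clique

*Proof of Theorem 2.5 under Conjecture 2.1.* Here $M$ is fixed. Take $k=\lfloor d^{1/4}\rfloor$. Since $K=\sqrt L/d$, the conjecture applies to $\mathrm{BPC}(L,d,K,k)$.

Apply Lemma 3.1 to every entry, with $T=Ld$. Under both hypotheses, the result is within total variation $O(T^{-2})$ of $\mathrm{BC}(L,d,K,k,\mu)$, where $\mu^2=\Theta(1/\log d)$. For large $d$, we have $\mu^2k\ge Md^{1/10}$.

By Lemma 6.1 and Theorem 5.3, an estimator with error $c\varepsilon M^{\ell/2}$ would solve BPC in polynomial time. ∎

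*Proof of Theorem 2.5 under Conjecture 2.2.* Take $s=4M+1$, $v=sd$ and
$$\kappa=\big\lfloor s(3K/4)^{1/(4M)}\big\rfloor=\Theta\big(d^{1/2-1/(4M)}\big).$$
Split the vertices into $s$ fixed parts of size $d$. Form an $L\times d$ matrix whose rows are tuples with one vertex from each of the first $4M$ parts, and whose columns are the vertices of the last part. Each entry records whether the corresponding hyperedge is present. Different entries use different hyperedges.

Under the null, the entries are independent fair bits. Under the alternative, the same is true outside an all-ones submatrix $P\times S$. With high probability, every part contains $(1+o(1))\kappa/s$ clique vertices. In that case $|P|=(3/4+o(1))K$, and $k/4\le|S|\le k$ for $k=\lceil2\kappa/s\rceil\ge d^{1/4}$.

Lemma 6.1 holds for all such $P$ and $S$, so the previous proof applies. ∎

### 6.3 The Exponent of the Logarithm

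*Proof of Theorem 2.7.* Take $M=\lfloor d^{\gamma/2}\rfloor$, $k=\lfloor d^{2/5}\rfloor$ and $\mu=d^{-1/10}$. For large $d$, we have $L=d^{4M}\le\exp(d^\gamma)$. Since $M\le d^{1/20}$, we also have $\mu^2k\ge Md^{1/10}$.

By Lemma 6.1 and Theorem 5.3, a polynomial-time estimator with error $c\varepsilon M^{\ell/2}$ solves the problem in Hypothesis 2.4. The total running time is $d^{O(M)}\le\exp(d^\gamma)$, contradicting the hypothesis.

It remains to express $M$ in terms of $\varepsilon$. We have $\log(1/\varepsilon)=2M\log d$ and $\log\log(1/\varepsilon)\ge\log M\ge(\gamma/3)\log d$. Therefore
$$M\ge\frac\gamma6\cdot\frac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)},$$
and $c'=c\gamma/6$ suffices. ∎

## 7 Moment Sketches from Tensor PCA

A spiked tensor of high order also carries the lower-order moments of its spike that have the same parity, and partial traces extract them. In this section $M$ is fixed. Choose $s\in\{M,M+1\}$ with $s\equiv\ell\pmod2$, and let $\eta=d^{-s/4-1}$.

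Let $g=(g_\beta)_{|\beta|=s}$ be the observed tensor. For $j\le M$ with $j\equiv s\pmod 2$, let $n_j$ be the number of multi-indices of degree $(s-j)/2$. For $\alpha\in\mathcal I$ of such a degree $j$, put
$$Z_{\alpha,\beta}=\frac{\theta_0w_j}{\sqrt{\alpha!}\;\eta\,n_j\,d^{j/2}}\cdot\mathbf 1\big[\beta-\alpha\in2\mathbb N^d\big].$$
All other rows of $Z$ are zero.

**Lemma 7.1.** *For large $d$, the pair $(Z,g)$ is a good moment sketch.*

*Proof.* Under the alternative, $\omega_\beta=\eta y^\beta$. Row $\alpha$ is supported on $n_j$ indices $\beta$, and each of them satisfies $y^\beta=y^\alpha$. With $u=y/\sqrt d$, it follows that
$$(Z\omega)_\alpha=\theta_0w_j\,u^\alpha/\sqrt{\alpha!}.$$
This also holds for the zero rows, since $w_j=0$ there. Lemma 3.3(1) now gives $F(x)=\theta_0q_1(\langle u,x\rangle)$. This is (S2) with $\lambda=\rho=1$ and $\xi=0$.

Since $n_j\ge d^{(s-j)/2}/s!$, the squared norm of row $\alpha$ is at most
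$$\frac{\theta_0^2w_j^2}{\eta^2n_jd^j}\le\frac{\varepsilon^2}{16}\,B^{2j}\,s!\,d^{2-j/2}=O_M\big(\varepsilon^2d^{2-m/2}\big).$$

Column $\beta$ has at most $2^s$ nonzero entries, because each requires $\alpha\le\beta$ coordinatewise. Applying Cauchy–Schwarz to each row shows that $\|Z\|^2$ is at most $2^s$ times the largest squared row norm. Since $m/2-2>a+1$, (S1) holds for large $d$. ∎

Lemma 7.1 and Theorem 5.3 prove Theorem 2.5 under Conjecture 2.3. This completes the proof of the main theorem.

## 8 Algorithms and Information-Theoretic Thresholds

We recall the known upper bounds to which our results should be compared.

**Information-Theoretically Optimal Algorithms.** Halfspaces have VC dimension $d+1$. With probability at least $2/3$, the empirical mass of every halfspace is therefore within $\varepsilon+O(\sqrt{d/n})$ of its mass under the clean Gaussian. Choose a Gaussian in the model that minimizes the largest such discrepancy. Comparing one-dimensional marginals shows that it has error $O(\varepsilon+\sqrt{d/n})$ in both $\mathrm{RE}_1$ and $\mathrm{RE}_2$, once this quantity is below a small constant. See [CGR18, DK23] for estimators of this kind. The task ruled out by Theorem 2.5 is thus statistically feasible when $M$ is large.

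**Polynomial-Time Algorithms.** Filtering achieves error $O(\varepsilon\sqrt{\log(1/\varepsilon)})$ for the mean with $\tilde O(d/\varepsilon^2)$ samples. For the covariance, it achieves error $O(\varepsilon\log(1/\varepsilon))$ with $\tilde O(d^2/\varepsilon^2)$ samples [DKK+16, DKK+17]. Theorem 2.7 matches these guarantees up to a factor of $(\log\log(1/\varepsilon))^{\ell/2}$.

## 9 Future Directions

1. Can the lower bounds be extended to an arbitrary polynomial number of samples in $d$ and $1/\varepsilon$? Pooled rejection needs a pool larger than the number of Hermite features, and this ties $\varepsilon$ to the degree of the decoy.
2. Does the full factor $\sqrt{\log(1/\varepsilon)}$ follow from Conjecture 2.1, 2.2 or 2.3 alone?
3. Can Corollary 2.6 be based on planted clique in ordinary graphs? Our reduction uses a very unbalanced bipartite graph.

## References

[BB20] M. Brennan and G. Bresler. Reducibility and statistical-computational gaps from secret leakage. COLT 2020.

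[BBH18] M. Brennan, G. Bresler and W. Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. COLT 2018. arXiv:1806.07508.

[BBH+21] M. Brennan, G. Bresler, S. Hopkins, J. Li and T. Schramm. Statistical query algorithms and low-degree tests are almost equivalent. COLT 2021.

[BH26] G. Bresler and A. Harbuzova. Average-case reductions for $k$-XOR and tensor PCA. arXiv:2601.19016.

[BR13] Q. Berthet and P. Rigollet. Complexity theoretic lower bounds for sparse principal component detection. COLT 2013.

[BRST21] J. Bruna, O. Regev, M. J. Song and Y. Tang. Continuous LWE. STOC 2021.

[CGR18] M. Chen, C. Gao and Z. Ren. Robust covariance and scatter matrix estimation under Huber's contamination model. Annals of Statistics, 2018.

[DK23] I. Diakonikolas and D. Kane. *Algorithmic High-Dimensional Robust Statistics.* Cambridge University Press, 2023.

[DKK+16] I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra and A. Stewart. Robust estimators in high dimensions without the computational intractability. FOCS 2016.

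[DKK+17] The same authors. Being robust (in high dimensions) can be practical. ICML 2017.

[DKK+18] The same authors. Robustly learning a Gaussian: getting optimal error, efficiently. SODA 2018.

[DKPP24] I. Diakonikolas, S. Karmalkar, S. Pang and A. Potechin. Sum-of-squares lower bounds for non-Gaussian component analysis. FOCS 2024.

[DKS17] I. Diakonikolas, D. Kane and A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. FOCS 2017.

[HL19] S. Hopkins and J. Li. How hard is robust mean estimation? COLT 2019.

[HSSS16] S. Hopkins, T. Schramm, J. Shi and D. Steurer. Fast spectral algorithms from sum-of-squares proofs. STOC 2016.

[LRV16] K. Lai, A. Rao and S. Vempala. Agnostic estimation of mean and covariance. FOCS 2016.

[LZ20] Y. Luo and A. Zhang. Open problem: average-case hardness of hypergraphic planted clique detection. COLT 2020.

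[WY20] Y. Wu and P. Yang. Polynomial methods in statistical inference: theory and practice. Foundations and Trends in Communications and Information Theory, 2020.

[ZX18] A. Zhang and D. Xia. Tensor SVD: statistical and computational limits. IEEE Transactions on Information Theory, 2018.
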